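# Approximate Counting at the Uniqueness Threshold in Spin Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li, Lu and Yin gave an FPTAS for the partition function of a two-state anti-ferromagnetic spin system on graphs of maximum degree at most $\Delta$, provided that uniqueness holds strictly on all regular trees of degree up to $\Delta$. We treat the boundary that their theorem leaves out. On the whole uniqueness region, boundary included, and for bounded or unbounded $\Delta$, we give a deterministic approximation scheme that runs in quasi-polynomial time. To our knowledge this is new even for the critical hardcore model.

We also give an FPRAS on the same region. With the known hardness results, this classifies the randomized approximability of these systems with no exceptional parameters. A deterministic polynomial-time scheme on the boundary remains open.

## 1 Introduction

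A two-state spin system on a graph $G=(V,E)$ gives a weight to each $\sigma\in\{\pm1\}^V$. The weight has a factor $\beta$ for each $(+,+)$ edge, $\gamma$ for each $(-,-)$ edge, and $\lambda$ for each $+$ vertex. The partition function $Z(G)$ is the total weight. Up to exchanging the spins, the system is *anti-ferromagnetic* if $0\le\beta\le\gamma$, $\beta\gamma<1$ and $\gamma,\lambda>0$.

Let $\hat x_d$ be the positive fixed point of $f_d(x)=\lambda\big(\frac{\beta x+1}{x+\gamma}\big)^d$. The infinite $(d+1)$-regular tree has a unique Gibbs measure exactly when $|f_d'(\hat x_d)|\le1$. Li, Lu and Yin [1] proved that strict inequality for all $1\le d<\Delta$ implies exponential decay of correlations, and hence an FPTAS. At equality the decay is no longer exponential, and their algorithm loses its guarantee.

### 1.1 Our results

Let $3\le\Delta\le\infty$. Call an anti-ferromagnetic $(\beta,\gamma,\lambda)$ *weakly up-to-$\Delta$ unique* if $|f_d'(\hat x_d)|\le1$ for all integers $1\le d<\Delta$.

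**Theorem 1.** *Fix weakly up-to-$\Delta$ unique parameters. There is a deterministic algorithm which, given an $n$-vertex graph $G$ of maximum degree at most $\Delta$ and $\epsilon\in(0,1)$, computes $\ln Z(G)$ within $\epsilon$ in time $\exp(O(\log^{c}(n/\epsilon)))$. Here $c$ is an absolute constant.*

**Theorem 2.** *Under the same hypothesis there is an FPRAS for $Z(G)$ on graphs of maximum degree at most $\Delta$.*

Sly and Sun [2] (see also [3]) proved that if $d\ge2$ and $|f_d'(\hat x_d)|>1$, there is no FPRAS on $(d+1)$-regular graphs unless $\mathrm{NP}=\mathrm{RP}$. Since $|f_1'(\hat x_1)|<1$ always holds, we obtain a full classification.

**Corollary 3.** *Assume $\mathrm{NP}\ne\mathrm{RP}$. An anti-ferromagnetic system has an FPRAS on graphs of maximum degree at most $\Delta$ if and only if it is weakly up-to-$\Delta$ unique.*

The natural common strengthening of the two theorems is an FPTAS on the boundary. We do not prove this. Our proof gives $c=32$ for finite $\Delta$ and $c=64$ in general, and we have not optimized these values.

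#### 1.1.1 Counting without exponential decay

We split the vertices into polylogarithmically many layers, each of which interacts weakly with itself once the earlier layers are summed out. To sum out a layer, we reveal its spins gradually through Gaussian noise.

The main step replaces this noise by a small distribution with the same low moments. Every node of the self-avoiding walk tree turns out to be close to a low-degree polynomial of the noise. These polynomials nearly satisfy the tree recursion, and that fact depends only on low moments. The recursion is stable even at the threshold, so the polynomials remain accurate under the new distribution.

### 1.2 Related works

The theorem of [1] extends those of Weitz [4] and of Sinclair, Srivastava and Thurley [5]. Yin and Zhang [6] recently made the exponent independent of the degree for the hardcore and zero-field Ising models, still at a fixed distance from the threshold. We know of no earlier deterministic $\exp(n^{o(1)})$-time algorithm at the threshold.

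Chen, Chen, Yin and Zhang [7] proved polynomial mixing for the critical hardcore and zero-field Ising models; see [8] for sharper hardcore bounds. Chen, Ju, Miao, Yin and Zhang [9] treat systems that are critical at the maximum degree, assuming that $\gamma<1$ or that the graph is regular. Theorem 2 adds general systems with $\gamma\ge1$ on irregular graphs, criticality at a smaller degree, and $\Delta=\infty$. Its proof adapts their edge-tilting dynamics and the variance argument of [7, 10].

Theorem 1 draws on several known ideas:

- The potential function is from [1], and its use with an $\ell_2$ norm follows [11].
- The layers are modelled on block elimination for Laplacians [12].
- The revealing process is stochastic localization [13, 14], run as a probability flow [15].
- Taking many small moment-matching steps is an idea from pseudorandomness [16].
- Lemma 10 combines Gaussian smoothing [17] with an Appell polynomial estimate of the kind used in work on the KLS conjecture [18, 19].

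## 2 Definitions and preliminaries

Graphs are simple and $n\ge3$. The parameters are fixed, weakly up-to-$\Delta$ unique, and computable to $b$ bits in time $\mathrm{poly}(b)$. Implicit constants may depend on them.

If $\gamma\le1$, then $|f_d'(\hat x_d)|>1$ for all large $d$ [1, Appendix A]. Thus $\Delta=\infty$ forces $\gamma>1$, and in all cases $x_*=\sup_{0\le d\le\Delta}\lambda\gamma^{-d}$ is finite.

### 2.1 The tree recursion

An *instance* $(F,\tau)$ consists of a set $F\subseteq V$ of free vertices and a spin $\tau(e)$ at the outer end of each edge $e$ leaving $F$. Its partition function $Z(F,\tau)$ includes the factors of the vertices in $F$ and of the edges meeting $F$. It is positive, because the all-minus configuration has positive weight. A *tilt* $y$ multiplies the weight of $\sigma$ by $e^{y\cdot\sigma}$, and $\mathbb E_y$ denotes the tilted expectation.

We use Weitz's self-avoiding walk tree [4] in the following form. A node $\alpha$ consists of an instance, a free vertex $v$ called its *label*, and, except at the root, an edge from $v$ leaving the free set. Let $h_\alpha(y)$ be the log-odds of $\sigma_v=+1$ when that edge is omitted. For a root labelled $u$ we write $h_u$.

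Let $e_i=vv_i$, $1\le i\le d$, be the remaining edges at $v$. Changing the spin at the $v$-end of these edges one at a time gives

$$
h_\alpha=\ln\lambda+2y_v+\sum_{i=1}^d\psi(h_i),\qquad \psi(h)=\ln\frac{\beta e^h+1}{e^h+\gamma}.\tag{1}
$$

If $e_i$ leaves $F$, then $h_i=\pm\infty$ according to $\tau(e_i)$. Otherwise $h_i$ is the value of a child. This child has free set $F\setminus\{v\}$, label $v_i$ and omitted edge $e_i$. In its instance the $v$-end of $e_j$ has spin $-$ for $j\le i$ and spin $+$ for $j>i$.

If $\beta=0$ and a boundary edge at $v$ has spin $+$, we call $v$ *forced*. Then $h_\alpha\equiv-\infty$, and we replace the node and its subtree by this constant. All remaining nodes have finite values. They correspond to distinct self-avoiding paths, so the depth is less than $n$.

### 2.2 The uniqueness condition

Put

$$
g(h)=-\psi'(h)=\frac{(1-\beta\gamma)e^h}{(\beta e^h+1)(e^h+\gamma)},\qquad \varphi(h)=\int_{-\infty}^h\sqrt{g}.
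$$

The function $\varphi$ is the potential of [1] in logarithmic coordinates. We have $|\psi'|\le\varphi'\le1$ and $g(h)\le e^h/\gamma$. A node with an untilted label has $e^{h_\alpha}\le x_*$, and therefore

$$
0\le\varphi(h_\alpha)\le B:=\big\lceil2\sqrt{x_*/\gamma}\,\big\rceil.\tag{2}
$$

**Lemma 4.** *Let $1\le d<\Delta$, $h=\ln\lambda+\sum_{i=1}^d\psi(h_i)$ and $h'=\ln\lambda+\sum_{i=1}^d\psi(h'_i)$. Then*

$$
|\varphi(h)-\varphi(h')|^2\le\frac1d\sum_i|\varphi(h_i)-\varphi(h_i')|^2.
$$

This is implicit in [1] under strict uniqueness. Appendix A gives a proof that includes the boundary. By taking limits, some inputs may be held at common infinite values.

## 3 Weak correlations on sparse sets

Let $3\le D\le n$, and let $V_0$ be the set of vertices of degree at most $D$. Set

$$
\eta=1/\lceil400\ln n\rceil,\qquad \kappa=\eta^2/(4B^2D^3).
$$

The *weight* of a walk is the product of $1/(\deg w-1)$ over its interior vertices $w$.

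**Definition 5.** Let $U\subseteq F\subseteq V_0$. We say that $U$ is *sparse in $F$* if, for each $u\in U$, the self-avoiding paths from $u$ to $U\setminus\{u\}$ with interior in $F\setminus U$ have total weight at most $\kappa$.

A sparse set is independent, since an edge has weight $1$. Moreover, $U\cap F'$ is sparse in $F'$ for every $F'\subseteq F$.

**Lemma 6.** *In polynomial time one can partition $V_0$ into $U_1,\dots,U_L$, with $L=O(D^4\log^3n)$, so that each $U_j$ is sparse in $F_j=U_1\cup\dots\cup U_j$.*

*Proof.* Given $F_{j-1}$, let $S=V_0\setminus F_{j-1}$. For distinct $u,u'\in S$, let $Q(u,u')$ be the total weight of non-backtracking walks from $u$ to $u'$ that have length at most $n$ and interior in $F_{j-1}$. It is computable by dynamic programming. Once the first edge is fixed, these weights are probabilities of disjoint events for the non-backtracking random walk. So each row of $Q$ sums to at most $D$.

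Color $S$ greedily with $q=\lceil2D/\kappa\rceil$ colors, each vertex taking the color that adds the least monochromatic $Q$-weight. The total monochromatic weight is at most $D|S|/q\le\kappa|S|/2$. Hence at least half of the vertices send weight at most $\kappa$ to their own color. Let $U_j$ be the largest color class among these vertices. It is sparse in $F_j$ and has size at least $|S|/(2q)$. Thus $L=O(q\log n)$. ∎

**Lemma 7.** *Let $U$ be sparse in $F$, let $(F,\tau)$ be an instance, and let $u\in U$ be unforced. For $y\in\mathbb R^U$ write $h_u(y)=2y_u+2b_u(y)$, so that $b_u$ does not depend on $y_u$.*

1. *(Stability) Suppose that a random tilt $y$ and random reals $\tilde h_\alpha$ satisfy (1) up to additive residuals $r_\alpha$. Then $\|\tilde h_u-h_u(y)\|_{L^2}\le2nD\max_\alpha\|r_\alpha\|_{L^2}$.*
2. *(Influence) $\|\nabla b_u\|_1\le\eta$. This remains true if one arbitrary vertex $w\in F$ receives a fixed additional tilt.*
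3. *(Range) $|b_u(y)-b_u(y')|\le\eta$ for all $y,y'$.*

*Proof.* Put $c_\alpha=D$ if the label of $\alpha$ is in $U$, and $c_\alpha=1/d$ otherwise. Define

$$
N_\alpha(r)=|r_\alpha|+\Big(c_\alpha\sum_{\text{children }\alpha'}N_{\alpha'}(r)^2\Big)^{1/2},
$$

with $N_\alpha(r)=|r_\alpha|$ at a leaf. By induction, $|\varphi(\tilde h_\alpha)-\varphi(h_\alpha)|\le N_\alpha(r)$. For labels outside $U$ this is Lemma 4. For labels in $U$, Cauchy–Schwarz and $|\psi'|\le\varphi'\le1$ give the stronger bound $|\tilde h_\alpha-h_\alpha|\le N_\alpha(r)$.

Let $W(\alpha)$ be the product of $c_{\alpha'}$ over the proper ancestors $\alpha'$ of $\alpha$. The function $N_u$ is a seminorm. On vectors supported on an antichain it equals the $W$-weighted $\ell_2$ norm. So if disjoint antichains $\mathcal A_i$ cover the support of $r$, then

$$
|\tilde h_u-h_u|\le\sum_i\Big(\sum_{\alpha\in\mathcal A_i}W(\alpha)r_\alpha^2\Big)^{1/2}.\tag{3}
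$$

Let $\mathcal U_i$ consist of the nodes labelled in $U$ that have exactly $i$ proper ancestors labelled in $U$. By sparsity their total weight satisfies $W(\mathcal U_i)\le(D\kappa)^i$.

*Item 1.* Group the nodes of an antichain by the last node $\alpha$ labelled in $U$ on their branch. Each group has weight at most $D^2W(\alpha)$, so the antichain has weight at most $D^2\sum_i(D\kappa)^i\le2D^2$. Apply (3) to the at most $n$ levels of the tree and take $L^2$ norms.

*Item 2.* Set $c_\alpha=D$ also at nodes labelled $w$. A branch contains $w$ at most once, so each weight grows by a factor of at most $D^2$. If $y_u=y_u'$, the values $h_\alpha(y')$ satisfy the recursion at $y$ with residuals of size at most $2\|y-y'\|_\infty$, supported on $\bigcup_{i\ge1}\mathcal U_i$. By (3),

$$
|b_u(y)-b_u(y')|\le D\sum_{i\ge1}(D\kappa)^{i/2}\,\|y-y'\|_\infty\le\eta\|y-y'\|_\infty.
$$

*Item 3.* Assume $y_u=y'_u$. Let $\mathcal B$ be the topmost nodes having a child labelled in $U$. Their labels are outside $U$, and $W(\mathcal B)\le DW(\mathcal U_1)\le D^2\kappa$. Every change of tilt reaches the root through $\mathcal B$, where $\varphi$ changes by at most $B$ by (2). The same induction, started at $\mathcal B$, gives $|h_u(y)-h_u(y')|\le BD\sqrt\kappa\le\eta$. ∎

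## 4 The deterministic algorithm

Fix an instance $(F,\tau)$ and a set $U$ that is sparse in $F$ and has no forced vertex. For $\sigma\in\{\pm1\}^U$, let $Z_\sigma>0$ be the total weight of its extensions to $F$. For $y\in\mathbb R^U$ define

$$
m_u(y)=\mathbb E_y\sigma_u=\tanh(h_u/2),\qquad \Lambda_u(y)=\sqrt{1-m_u^2}=\operatorname{sech}(h_u/2).
$$

By Lemma 7, the functions $h_u/2$, $m_u$, $\Lambda_u$ and $\ln\Lambda_u$ are $2$-Lipschitz in $\ell_\infty$.

Let $k\ge\ln n$ be an integer, and put $a=1/(120k)$ and $M=2^k$. Call a quantity *negligible* if it is at most $(nk)^{O(1)}2^{-k}$, uniformly over instances and tilts.

Fix $v\in U$ and let $U'=U\setminus\{v\}$. Given a tilt $y$, a vector $\xi\in\mathbb R^{U'}$ and a map $p:\mathbb R^U\to\mathbb R^U$, set $Y^i_v=y_v$ and

$$
Y^i_u=y_u+\frac{ia}{M}\Big(\xi_u+\frac aM\sum_{l<i}p_u(Y^l)\Big)\qquad(u\in U',\ 0\le i\le M).\tag{4}
$$

Write $T_p(y,\xi)=Y^M$. From now on $Y^i$ denotes the sequence for $p=m$. If $\tilde Y^i$ satisfies (4) with $m(\tilde Y^l)+e_l$ in place of $p(Y^l)$, then

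$$
\max_i\|\tilde Y^i-Y^i\|_\infty\le\frac{2a^2}{M}\sum_{l<M}\|e_l\|_\infty.\tag{5}
$$

Indeed, the left side $E$ satisfies $E\le2a^2E+\frac{a^2}M\sum_l\|e_l\|_\infty$.

Let $\nu$ be a distribution on $\mathbb R^{U'}$ whose moments of degree at most $2k^2$ equal those of the standard Gaussian. Appendix B constructs one with at most $(n+1)^{2k^2}$ atoms. The next lemma is the main step of the analysis.

**Lemma 8.** *There is a negligible $\delta$ such that, for every $y$ and every $u\in U'$,*

$$
\big|\mathbb E_{\xi\sim\nu}\,m_v(T_m(y,\xi))-m_v(y)\big|\le\delta,\qquad
\mathbb E_{\xi\sim\nu}\,\Lambda_u(T_m(y,\xi))\le e^{-a^2/2}\Lambda_u(y)+\delta.
$$

We first deduce Theorem 1 and then prove the lemma.

### Proof of Theorem 1

Suppose that every $\ln Z_\sigma$ can be computed within $\zeta$. For $s\in\{\pm1\}^{U'}$ we can then compute, within $\zeta$, the conditional mean

$$
m_v(y_v\mid s)=\tanh\Big(y_v+\frac12\ln\frac{Z_{(+,s)}}{Z_{(-,s)}}\Big).
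$$

Given an approximation $p$ of $m$, define a new approximation $p'$ as follows. Starting from $y^0=y$, set $y^{t+1}=T_p(y^t,\xi^t)$ for $t<R=4k/a^2$, with independent $\xi^t\sim\nu$. For $u\in U'$ let $s_u\in\{\pm1\}$ be the sign of $p_u(y^R)$. Let $p'_v(y)$ be the expectation of the estimate of $m_v(y_v\mid s)$. We compute this expectation by enumerating all sequences $(\xi^t)$.

**Lemma 9.** *If $\|p(y)-m(y)\|_\infty\le\theta\le1/16$ for all $y$, then $\|p'(y)-m(y)\|_\infty\le\theta/4+\zeta+\delta'$ for all $y$, where $\delta'$ is negligible.*

*Proof.* By (5), $y^{t+1}$ is within $2a^2\theta\le a^2/8$ of $T_m(y^t,\xi^t)$. On the segment joining them, each $\Lambda_u$ varies by a factor of at most $e^{a^2/4}$. Put $\Lambda=\sum_{u\in U'}\Lambda_u$. Lemma 8 and induction give

$$
\mathbb E\Lambda(y^t)\le ne^{-a^2t/4}+2nt\delta.\tag{6}
$$

We have $|\partial_um_v|=|\mathrm{Cov}(\sigma_u,\sigma_v)|\le\Lambda_u$. With Lemma 7, this gives $\sum_{u\in U'}|\partial_um_v|\le\min\{\eta,2\Lambda(y^{t+1})\}$ on the same segment. Sum over the rounds, using Lemma 8 and (6). Up to a negligible term,

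$$
|\mathbb E\,m_v(y^R)-m_v(y)|\le2\theta\int_0^\infty\min\{\eta,2ne^{-t/4}\}\,dt=8\theta\eta\Big(1+\ln\frac{2n}\eta\Big)\le\frac\theta4.
$$

Finally, $s_um_u(y^R)\ge-1/16$. Under the tilt $y^R$, therefore, $\Pr[\sigma_u\ne s_u]=(1-s_um_u)/2\le\Lambda_u$. Hence $|m_v(y^R)-m_v(y_v\mid s)|\le2\Lambda(y^R)$, whose expectation is negligible by (6). ∎

Assume $\max\{\delta',2^{-k}\}\le\zeta\le1/100$. As the initial $p_v(y)$, take the estimate of $m_v(y_v\mid s)$ for $s\equiv-1$. Letting $y_{U'}\to-\infty$ in Lemma 7(3) shows that its error is at most $\eta+\zeta\le1/16$. After $k$ applications of Lemma 9 the error is at most $3\zeta$.

Now pin the vertices of $U$ one at a time, each to the spin whose estimated probability at $y=0$ is at least $1/2$. Pinning preserves sparsity and forces no other vertex of $U$. The logarithm of each probability is known within $4\zeta$. Dividing the final $Z_\sigma$ by the product of these probabilities gives $\ln Z(F,\tau)$ within $5n\zeta$.

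**Bounded degree graphs.** Take $D=\min\{\Delta,n\}$ and the layers of Lemma 6, and let $\zeta_j=(10n)^{j-L}\epsilon/10$. We compute $\ln Z(F_j,\tau)$ within $\zeta_j$, for any $\tau$, by recursion on $j$. The case $F_0=\emptyset$ is trivial.

For $j\ge1$, pin the forced vertices of $U_j$ to $-1$ and let $U$ be the rest of $U_j$. Each $Z_\sigma$ is an explicit factor times some $Z(F_{j-1},\tau')$. So the procedure above applies with $\zeta=2\zeta_{j-1}$, and its error is at most $\zeta_j$. The assumption on $\zeta$ holds for a suitable $k\ge L$ with

$$
k=O(L\log n+\log(1/\epsilon))=O(D^4\log^4n+\log(1/\epsilon)).
$$

One evaluation of $p'$ makes $O(nRM)(n+1)^{2k^2R}=\exp(O(k^6))$ calls to $p$ and to the previous layer. The recursion has depth $O(kL)=O(k^2)$, so there are $\exp(O(k^8))$ calls in all.

We round every returned value to $O(k)$ binary places, which adds only negligible errors. All queried tilts are then rational with $\mathrm{poly}(k)$ bits per coordinate. The total time is $\exp(O(k^8))$.

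**Arbitrary graphs.** If $\Delta=\infty$, then $\gamma>1$ and $\Pr[\sigma_w=+1]\le\lambda\gamma^{-\deg w}$ for every vertex $w$. Choose $D=O(\log(n/\epsilon))$, with $D\le n$, so that all vertices outside $V_0$ are $-1$ with probability at least $1-\epsilon/4$. Pinning them to $-1$ changes $\ln Z$ by at most $\epsilon/2$. The same algorithm now applies to $V_0$, with $k=O(\log^8(n/\epsilon))$. ∎

### Proof of Lemma 8

**Step 1: Gaussian noise.** Let $\xi$ be standard Gaussian, and draw $\sigma$ independently under the tilt $y$. Given $\xi+t\sigma_{U'}=z$, the law of $\sigma$ is the one with tilt $y+tz$. So the density $\rho_t$ of $\xi+t\sigma_{U'}$ satisfies

$$
\partial_t\rho_t=-\operatorname{div}\big(\rho_t(z)\,m_{U'}(y+tz)\big).
$$

The velocity field is smooth, bounded and Lipschitz. Hence the solution of $\dot z=m_{U'}(y+tz)$ with $z(0)=\xi$ has density $\rho_t$ at time $t$.

Put $Y(t)=y+tz(t)$. The tower property gives $\mathbb E\,m_v(Y(a))=m_v(y)$. Since $\sqrt{1-x^2}$ is concave, observing only coordinate $u$ can only increase $\mathbb E\Lambda_u$. With $\phi$ the standard normal density, this gives

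$$
\mathbb E\Lambda_u(Y(a))\le\Lambda_u(y)\int\sqrt{\phi(x-a)\phi(x+a)}\,dx=e^{-a^2/2}\Lambda_u(y).
$$

The points $Y(ia/M)$ satisfy (4) with errors $\|e_l\|_\infty\le2a(\|\xi\|_\infty+2a)/M$. By (5), the lemma holds for Gaussian $\xi$. It remains to compare the Gaussian with $\nu$.

**Step 2: derivative bounds.** Write $\|\cdot\|_{\rm HS}$ for the Euclidean norm of a tensor.

**Lemma 10.** *Let $\sigma\in\{\pm1\}^N$ and $f\in\mathbb R$ be random variables on a finite probability space. If $\mathrm{Cov}_y(\sigma)\preceq2I$ for every tilt $y$, then for all $j\ge1$,*

$$
\|\nabla_y^j\,\mathbb E_yf\|_{\rm HS}\le j!\,3^j\sqrt{\mathrm{Var}_yf}.
$$

*Proof.* We may work at $y=0$. Let $X=\sigma+2\xi$ with $\xi$ an independent standard Gaussian. The density of $X$ is proportional to $e^{-|x|^2/8}\,\mathbb Ee^{x\cdot\sigma/4}$. Its negative logarithm has Hessian at least $I/4-2I/16=I/8$. The Brascamp–Lieb inequality therefore gives $\mathrm{Var}\,A(X)\le8\,\mathbb E|\nabla A(X)|^2$ for every polynomial $A$.

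For a symmetric $j$-tensor $S$, define the Appell polynomial

$$
A_S(x)=\Big\langle S,\ \nabla_z^j\frac{e^{z\cdot x}}{\mathbb Ee^{z\cdot X}}\Big|_{z=0}\Big\rangle.
$$

For $j\ge1$ we have $\mathbb EA_S(X)=0$ and $\partial_uA_S=jA_{S(u,\cdot)}$. Induction gives $\mathbb EA_S(X)^2\le8^j(j!)^2\|S\|_{\rm HS}^2$.

The Gaussian factors cancel in $\mathbb E[fe^{z\cdot X}]/\mathbb Ee^{z\cdot X}$, so this ratio is $\mathbb E_zf$. Thus $\langle S,\nabla^j\mathbb E_zf|_{z=0}\rangle=\mathrm{Cov}(f,A_S(X))$. Apply Cauchy–Schwarz. ∎

For a smooth map $\Psi$ between Euclidean spaces, let

$$
\mathcal M_\Psi(t)=\sum_{j\ge1}\frac{t^j}{j!}\ \sup_{x,\ |c|=1}\|\nabla^j(c\cdot\Psi)(x)\|_{\rm HS}.
$$

Then $\mathcal M_{\Phi\circ\Psi}\le\mathcal M_\Phi\circ\mathcal M_\Psi$ coefficientwise, and likewise at a single base point. To see this, view each $\nabla^j\Psi$ as the operator $c\mapsto\nabla^j(c\cdot\Psi)$. Each term of the higher-order chain rule applies a tensor product of such operators to a derivative of $\Phi$, and operator norms multiply under tensor products.

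Since $\mathrm{Cov}(\sigma_u,\sigma_{u'})=\partial_{u'}m_u$, Lemma 7(2) bounds the absolute row sums of $\mathrm{Cov}_y(\sigma_U)$ by $2$. Lemma 10 with $f=c\cdot\sigma_U$ gives $\mathcal M_m(1/12)\le\sqrt2/3<1$.

Next let $\alpha$ be any node, with label $w$, in a tree rooted in $U$. The free vertices of $U$ are still sparse in the instance of $\alpha$, and those that are forced have constant spins. Given a base point $y^0$, add a tilt at $w$ that makes $\mathbb E_{y^0}\sigma_w=0$ in this instance. The covariance bound persists by Lemma 7(2), and

$$
h_\alpha(y)-h_\alpha(y^0)=2\operatorname{artanh}\mathbb E_y\sigma_w.
$$

Lemma 10 and the chain rule give $\mathcal M_{h_\alpha}(t)\le2\operatorname{artanh}\frac{3t}{1-3t}$ coefficientwise. In particular $\mathcal M_{h_\alpha}(1/12)\le\ln2<1$.

Regard $Y^i$ as a function of $\xi$. By (4) and induction on $i$,

$$
\mathcal M_{Y^i}\big(1/(24a)\big)\le1/24+a^2\le1/12.
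$$

So $H_{i,\alpha}(\xi)=h_\alpha(Y^i)$ satisfies

$$
\|\nabla^jH_{i,\alpha}\|_{\rm HS}\le j!\,(24a)^j=j!\,(5k)^{-j}\qquad(j\ge1).\tag{7}
$$

**Step 3: polynomial approximation.** Write $\|\cdot\|_q$ for Gaussian $L^q$ norms and $\|\cdot\|_\nu$ for the norm of $L^2(\nu)$. Let $H=H_{i,\alpha}$ have Gaussian mean $\bar H$. Let $P=P_{i,\alpha}$ be the part of its Hermite expansion of degree less than $k$.

The part of $H$ of degree at least $j$ has squared norm at most $\mathbb E\|\nabla^jH\|_{\rm HS}^2/j!$. By (7), its norm is at most $(5\sqrt k)^{-j}$ for $1\le j\le k$. Gaussian hypercontractivity states that $\|f\|_q\le(q-1)^{j/2}\|f\|_2$ when $q\ge2$ and $f$ has degree $j$. Hence

$$
\|H-P\|_2\le2^{-k},\qquad \|P-\bar H\|_{2k}\le\sum_{j\ge1}(\sqrt2/5)^j\le\frac12.\tag{8}
$$

Let $\chi$ be one of $\psi(h)$, $\tanh(h/2)$ and $\operatorname{sech}(h/2)$. Each is $1$-Lipschitz on $\mathbb R$ and is analytic with $|\chi'|\le2$ on the strip $|\operatorname{Im}h|\le1$. Cauchy's estimate gives $|\chi^{(k)}|\le2\,k!$ on $\mathbb R$.

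Let $Q^\chi$ be the Taylor polynomial of $\chi$ at $\bar H$ of degree $k-1$, evaluated at $P$. It has degree at most $k^2$ in $\xi$, and $|\chi(P)-Q^\chi|\le2|P-\bar H|^k$ everywhere. The polynomial $(P-\bar H)^{2k}$ has the same mean under both measures. So (8) gives

$$
\|\chi(P)-Q^\chi\|_\nu\le2\cdot2^{-k},\qquad \|\chi(H)-Q^\chi\|_2\le3\cdot2^{-k}.\tag{9}
$$

**Step 4: transfer to $\nu$.** Define $\tilde Y^i$ by (4) with $\tanh(P_{l,u}/2)$ in place of $p_u(Y^l)$. For a node $\alpha$ with label $w$, put

$$
r_{i,\alpha}=P_{i,\alpha}-\ln\lambda-2\tilde Y^i_w-\sum_{\alpha'}\psi(P_{i,\alpha'}).
$$

The sum runs over the inputs of $\alpha$, constant inputs are unchanged, and $\tilde Y^i_w=0$ for $w\notin U$.

Replace each term $\chi(P)$ here, including those inside $\tilde Y^i_w$, by its $Q^\chi$. This gives a polynomial $r^*$ of degree at most $k^2$. The replaced terms have total absolute coefficient at most $D+1$.

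By (1) and (4), the expression for $r_{i,\alpha}$ vanishes identically if every $P$ is replaced by its $H$. So (8) and (9) give $\|r^*\|_2\le(3D+4)2^{-k}$. Moment matching gives $\|r^*\|_\nu=\|r^*\|_2$, and another use of (9) yields

$$
\|r_{i,\alpha}\|_\nu\le(5D+6)2^{-k}.
$$

By Lemma 7(1), $\|P_{i,u}-h_u(\tilde Y^i)\|_\nu$ is negligible for all $i$ and all $u\in U$. Thus $\tilde Y$ is a perturbation of $Y$ as in (5), with errors that are negligible in $L^2(\nu)$. Since (5) averages these errors, $\|\tilde Y^M-Y^M\|_\infty$ is negligible in $L^2(\nu)$. Hence so is $P_{M,u}-H_{M,u}$.

By (9), $\chi(H_{M,u})$ is now negligibly close to the same polynomial $Q^\chi$ under both measures. Its two means therefore differ negligibly. Taking $\chi(h)=\tanh(h/2)$ and $\chi(h)=\operatorname{sech}(h/2)$ transfers the bounds of Step 1 to $\nu$. ∎

**Remark.** The proof also covers the ferromagnetic Ising model with $\beta=\gamma=\Delta/(\Delta-2)$ and finite $\Delta$. There $g=|\psi'|\le1/(\Delta-1)$ gives Lemma 4 directly, and $\varphi$ is bounded. We thus obtain a deterministic quasi-polynomial scheme at the point for which Miao [20] asks for an FPTAS.

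## 5 The randomized algorithm

We now prove Theorem 2. By the standard reduction from counting to sampling, it suffices to sample approximately from an arbitrary instance in polynomial time.

Let $D_0=\Delta$ if $\Delta$ is finite. Otherwise choose a constant $D_0\ge1$ such that $d^2\lambda\gamma^{-d-1}\le1/(d+1)$ for all $d\ge D_0$. Call a vertex *heavy* if its degree exceeds $D_0$, and *light* otherwise. Let $E_0$ be the set of edges joining two free light vertices.

For $0\le t\le t_1=\ln\frac2{1+\beta\gamma}$, let $\mu_t$ be the Gibbs measure in which each bichromatic edge of $E_0$ has weight $e^{-t}$.

**Contraction.** Define $s\in[t,1]$ by $e^t=(1+s)/(1+s\beta\gamma)$. Across an edge of $E_0$, the recursion for any pinning of $\mu_t$ first replaces the child's odds $x$ by

$$
x'=(x+s\gamma)/z,\qquad z=1+s\beta x,
$$

and then applies (1). We have $0\le dx'/dx\le z^{-2}$, $\beta x'+1\ge(\beta x+1)/z$ and $x'+\gamma\ge(x+\gamma)/z$. Since $x\le x_*$, there is a constant $c\in(0,1/2]$ such that

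$$
\Big(\frac{d\varphi(\ln x')}{d\varphi(\ln x)}\Big)^2=\frac{x(\beta x+1)(x+\gamma)}{x'(\beta x'+1)(x'+\gamma)}\Big(\frac{dx'}{dx}\Big)^2\le\frac{x}{x+s\gamma}\le e^{-2ct}.
$$

Measure changes at non-root nodes in $\varphi$. Each edge of $E_0$ damps a change by $e^{-ct}$. By Lemma 4, a non-root node changes by at most the largest change among its inputs. A heavy non-root node gains a further factor $(d+1)^{-1/2}$, because its gradient has $\ell_1$ norm

$$
\sum_i\sqrt{g(h)g(h_i)}\le d\sqrt{\lambda\gamma^{-d-1}}.
$$

Every edge of a branch is in $E_0$ or has a heavy endpoint. So a branch of length $\ell$ has total damping $O(e^{-ct\ell/2})$. The log-odds at the root changes by at most the sum of the changes at its children.

**Sampling at time $t_1$.** As in [1], cut each branch once the product of $d+1$ over its interior nodes exceeds $K$, and give the cut node the value $\ln x_*$. The remaining tree has size $\mathrm{poly}(n)K$.

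The damping on a cut branch is at most $\prod_{\rm heavy}(d+1)^{-1/2}$, and it is also exponentially small in the length. Light degrees are bounded, so the geometric mean of these two bounds is $O(K^{-\Omega(1)})$. By (2), the error at the root is $O(nK^{-\Omega(1)})$. Thus we can approximate marginals, and hence sample sequentially, for every pinning of $\mu_{t_1}$ in polynomial time.

**Influences.** Let $\mathcal E$ be the family of events $\{\sigma_w=+1,\sigma_{w'}=-1\}$ for $ww'\in E_0$, in both orientations. Under any pinning of $\mu_t$, consider a light vertex $u$ whose spin is not determined.

The sum $\sum_{A\in\mathcal E}|\Pr[A\mid\sigma_u=+1]-\Pr[A\mid\sigma_u=-1]|$ is the derivative of $h_u$ at $\omega=0$ when each event is given a weight $e^{\pm\omega}$ with a suitable sign. The tree recursion holds for arbitrary edge weights. This perturbation contributes at most $2D_0$ directly to the derivative at each node. By the damping bound, the sum is $O(\sum_\ell e^{-ct\ell/2})=O(1/t)$.

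Conditioning on an event $A'\in\mathcal E$ of positive probability pins at most two light vertices. So, for a constant $C$,

$$
\sum_{A\in\mathcal E}|\Pr[A\mid A']-\Pr[A]|\le\rho(t):=\min\{n^2,C/t\}.
$$

Omit events of probability zero. The matrix with entries $\Pr[A\mid A']-\Pr[A]$ is similar to the Gram matrix of the functions $(1_A-\Pr[A])/\sqrt{\Pr[A]}$. Hence, for every $f$,

$$
\sum_{A}\mathrm{Cov}(f,1_A)^2/\Pr[A]\le\rho(t)\,\mathrm{Var}f.\tag{10}
$$

**The chain.** Draw $\sigma\sim\mu_0$. Each event of $\mathcal E$ that holds is announced at the times of an independent rate-one Poisson process. Given the announcements $\mathcal F_t$ up to time $t$, the law of $\sigma$ is a pinning of $\mu_t$.

The martingale $\mathbb E[f\mid\mathcal F_t]$ jumps by $\mathrm{Cov}(f,1_A)/\Pr[A]$ at rate $\Pr[A]$, both computed under this law. Between jumps it has finite variation. By (10), $\mathcal V(t)=\mathbb E\,\mathrm{Var}(f\mid\mathcal F_t)$ satisfies $\mathcal V'\ge-\rho\mathcal V$. Therefore

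$$
\mathcal V(t_1)\ge\exp\Big(-\int_0^{t_1}\rho\Big)\mathrm{Var}_{\mu_0}f\ge n^{-O(1)}\,\mathrm{Var}_{\mu_0}f.
$$

One step of our chain generates the announcements up to time $t_1$ and resamples $\sigma$ given them. The chain is reversible and positive semidefinite, and its Dirichlet form is $\mathcal V(t_1)$. So its spectral gap is $n^{-O(1)}$. The all-minus configuration has probability $e^{-O(n^2)}$, and the chain mixes from it in polynomially many steps. Each step can be simulated to inverse-polynomial accuracy by the sampler at time $t_1$. This proves Theorem 2. ∎

## Appendix A. Proof of Lemma 4

In $\varphi$-coordinates the recursion has partial derivatives $-\sqrt{g(h)g(h_i)}$. By the mean value theorem it suffices to show that $g(h)\sum_ig(h_i)\le1/d$.

In terms of $s=\psi(h_i)$,

$$
g(h_i)=\frac{1+\beta\gamma-\gamma e^s-\beta e^{-s}}{1-\beta\gamma},
$$

which is concave. So we may assume that all $h_i$ equal some $z$. With $J(z)=\ln\lambda+d\psi(z)$, we must show that $d^2g(z)g(J(z))\le1$.

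This product tends to $0$ as $z\to\pm\infty$. Take a maximizer $z$, and put $p=dg(z)$ and $q=dg(J(z))$. The function

$$
\ell(z)=(\ln g)'(z)=1-\frac{e^z}{e^z+\gamma}-\frac{\beta e^z}{\beta e^z+1}
$$

is strictly decreasing, and stationarity gives $\ell(z)=p\,\ell(J(z))$. If $\ell(z)=0$, then $J(z)=z$ and $p=q=|f_d'(\hat x_d)|\le1$.

Otherwise $z$ and $J(z)$ lie in an interval on which $\ell$ has constant sign. On that interval $g$ is monotone, and it decreases as $|\ell|$ increases. If $p\le1$, it follows that $q\le p$, and we are done. If $p>1$, it follows that $q>p$. The fixed point $\ln\hat x_d$ of the decreasing map $J$ lies between $z$ and $J(z)$. Then $|f_d'(\hat x_d)|=dg(\ln\hat x_d)>1$, a contradiction. ∎

## Appendix B. The moment-matching distribution

Let $r=2k^2$. Round the nodes of the $(r+1)$-point Gauss–Hermite rule to $\mathrm{poly}(r)$ bits. Give each node the Gaussian mean of its Lagrange basis polynomial as its weight. These weights are rational and reproduce all moments of degree at most $r$. They are positive, because the original weights and node separations are at least $2^{-\mathrm{poly}(r)}$.

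Now add coordinates one at a time. The product of the current distribution with this rule has the Gaussian moments up to degree $r$. Replace its weights by a basic nonnegative solution of these moment equations. There are at most $(n+1)^r$ equations, so at most that many atoms remain. Linear programming carries out the construction in time $n^{O(r)}$.
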